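\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\mbf}{\mathbf}
\newcommand{\mbb}{\mathbb}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\git}{/\!\!/}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\spc}{sp}
\DeclareMathOperator{\MB}{MB}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
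\newtheorem{defn}[thm]{Definition}
\allowdisplaybreaks[4]

\begin{document}

\title[Quiver varieties, quantization and monodromy]{Quiver varieties, quantization in characteristic $p$ and the monodromy of the Dubrovin connection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the monodromy conjecture of Bezrukavnikov and Okounkov for the Nakajima varieties of all quivers: the derived equivalences coming from quantization in large characteristic act on equivariant $K$-theory by the transport of the Dubrovin connection. The proof identifies both sides with the window equivalences of geometric invariant theory. As an application, the monodromy representation lifts to the equivariant derived category of coherent sheaves.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{\textbf{Introduction}}

\subsection{The Dubrovin connection and derived equivalences}

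Let $X_\theta$ be a Nakajima quiver variety, the symplectic reduction of $T^*R$ by $G=\prod_i GL(v_i)$ at a generic stability parameter $\theta\in\Lambda=\Hom(G,\mbb{C}^*)$. We choose the presentation so that the moment map is flat. Every Nakajima variety has such a presentation (Lemma \ref{flat}). A torus $T$ acts on $X_\theta$ and scales the symplectic form by a character $q$, and we put $\hbar=c_1(q)$.

The flat sections of the Dubrovin connection are the solutions of
\begin{equation}\label{qde}
\partial_\chi\Psi(\zeta)=c_1(\mc{O}(\chi))*_z\Psi(\zeta),\qquad \chi\in\Lambda,\quad \zeta\in\Lambda_{\mbb{C}},\quad z=e^{-\zeta},
\end{equation}
where $*_z$ is the quantum product on $H_T^*(X_\theta)$. With $\kappa=\det R\in\Lambda$, the connection is regular on
\begin{equation}
\mc{K}=\{z\in\Lambda\otimes\mbb{C}^*:\ (-1)^{\pr{\kappa}{\alpha}}z^\alpha\neq1\ \text{ for }0<\alpha\leq\mbf{v}\}.
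\end{equation}
For the instanton moduli space $M(n,r)$, the monodromy was expressed through the quantum toroidal algebra by Smirnov \cite{S21} when $r=1$ and by Zhu \cite{Z24} for all $r$.

The same monodromy is expected to have a categorical origin. In characteristic $p\gg0$, each $\lambda\in\Lambda$ gives a quantization of $X_\theta$. It is an Azumaya algebra which splits near the central fibre, and its algebra of global sections $A_\lambda$ does not depend on $\theta$. When derived localization holds, one gets equivalences
\begin{equation}\label{BK}
D^b(X_\theta)\cong D^b(A_\lambda)\cong D^b(X_{\theta'})
\end{equation}
near the central fibres. They lift to $T$-equivariant equivalences over $\mbb{C}$ \cite{BFG,K08}. Bezrukavnikov and Okounkov conjectured that the induced maps on $K$-theory are the transport of \eqref{qde} along paths determined by $\lambda/p$. See \cite[Conjecture 1]{ABM}, \cite[\S1.6.2]{MO} and \cite[\S3.2]{O17}. In this paper we prove this statement.

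\subsection{Main result}

An \textbf{alcove} is a connected component of the complement in $\Lambda_{\mbb{R}}$ of the hyperplanes $\pr{\delta}{\alpha}\in\mbb{Z}$, $0<\alpha\leq\mbf{v}$. Following Halpern-Leistner and Sam \cite{HLS}, an alcove $\mf{a}$ defines a \emph{window} in the derived category of the quotient stack, and hence an equivalence
\[
\Phi^{\mf{a}}_{\theta',\theta}:D^b_T(X_\theta)\longrightarrow D^b_T(X_{\theta'}).
\]
Our first result is that quantization produces exactly these functors.

\begin{thm}[See Theorems \ref{localization} and \ref{comparison}]\label{intro1}
There is a constant $C$ with the following property. Let $p\gg0$, and let $\lambda\in\Lambda$ be such that $\pr{\lambda}{\alpha}$ is at distance more than $C$ from $p\mbb{Z}$ for all $0<\alpha\leq\mbf{v}$. Then derived localization holds at $\lambda$ for every generic $\theta$. The lift of \eqref{BK} to $\mbb{C}$ is $\Phi^{\mf{a}}_{\theta',\theta}$, where $\mf{a}$ is the alcove containing $\lambda/p$.
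\end{thm}

A splitting bundle is unique only up to a line bundle. The one used here is fixed in Proposition \ref{splitting}.

To $F\in K_T(X_\theta)$ we attach Iritani's flat section $\mf{s}_\theta(F)$. It is asymptotic to $e^{c_1(\zeta)}\widehat\Gamma\Ch(F)$ as $\re\zeta\to\infty$ in the direction $\theta$. An alcove gives a convex tube
\begin{equation}\label{tube}
\Omega_{\mf{a}}=\Big\{\zeta\in\Lambda_{\mbb{C}}:\ -\frac{\im\zeta}{2\pi}-\frac{\kappa}{2}\in\mf{a}\Big\},
\end{equation}
which avoids the singularities and reaches the large volume limit of every $X_\theta$.

\begin{thm}[See Theorem \ref{transport}]\label{intro2}
For every alcove $\mf{a}$ and all generic $\theta,\theta'$ there is an integer $m$ such that, after analytic continuation to $\Omega_{\mf{a}}$,
\[
\mf{s}_{\theta'}(q^{-m}\Phi^{\mf{a}}_{\theta',\theta}F)=e^{\hbar\pr{\zeta}{\rho}}\spc\big(\mf{s}_\theta(F)\big)\qquad\text{for all }F\in K_T(X_\theta).
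\]
Here $\spc:H_T^*(X_\theta)\to H_T^*(X_{\theta'})$ is the isomorphism given by the common deformation of the two varieties, and $\rho$ compares the linearizations of their line bundles. Neither depends on $\mf{a}$.
\end{thm}

These two theorems together give the conjecture.

\begin{thm}[See Theorem \ref{main}]\label{intro3}
For every Nakajima quiver variety, the equivalences \eqref{BK}, normalized by powers of $q$, and the twists by line bundles define an action of $\pi_1(\mc{K})$ on $D^b_T(X_\theta)$. The map $\mf{s}_\theta$ intertwines the induced action on $K_T(X_\theta)$ with the monodromy of the Dubrovin connection.
\end{thm}

In particular, the monodromy preserves the integral, non-localized lattice $K_T(X_\theta)$. The quiver may have loops and multiple edges, and nothing is assumed about the fixed points of $T$.

For the Springer resolution the conjecture follows from \cite{BMO,BR}. Bezrukavnikov and Okounkov have announced a proof in lectures, for quiver varieties in 2017 and for ``many'' symplectic resolutions in 2022 \cite{O22}; see also \cite{O17}. To our knowledge it has not appeared. Our argument is independent of that work and does not use stable envelopes. The window equivalences and their groupoid relations are due to \cite{HLS}, where they were proposed as a substitute for quantization in characteristic $p$. Theorem \ref{intro1} shows that the two constructions agree. For hypertoric varieties, the tilting bundles of the quantization were computed in \cite{MW}.

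The idea that windows are the convergence conditions of Mellin--Barnes integrals comes from physics \cite{HR}. For torus quotients, such integrals were matched with derived equivalences in \cite{BH,SV,AL}. Their $q$-difference analogues appear in \cite{O20}.

There are two main new points. First, we split the Weyl algebra on the whole quotient stack, including the unstable locus. The window condition can then be read off at the origin, where it becomes the fact that the exponents in a truncated polynomial ring lie between $0$ and $p-1$. Second, the Mellin--Barnes integrals determine the flat sections only up to an unknown gauge transformation. We remove it by comparing two opposite filtrations on cohomology.

\subsection{Outline of the paper}
Section two treats quiver varieties and windows. Section three constructs the splitting and proves Theorem \ref{intro1}. Section four relates the Dubrovin connection to vertex functions with descendants, and section five continues these functions analytically. Section six computes the transport and the monodromy, and ends with the case of the instanton moduli space.

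\section{\textbf{Quiver varieties and windows}}

\subsection{Nakajima quiver varieties}\label{setup}
Fix a finite quiver with vertex set $I$, and dimension vectors $\mbf{v},\mbf{w}$ with all $v_i>0$. Put
\[
R=\bigoplus_{i\to j}\Hom(\mbb{C}^{v_i},\mbb{C}^{v_j})\oplus\bigoplus_i\Hom(\mbb{C}^{w_i},\mbb{C}^{v_i}),\qquad V=R\oplus R^*.
\]
Let $T=A\times\mbb{C}^*_q$, where $A$ rescales the arrows and the framing coordinates and $\mbb{C}^*_q$ rescales $R^*$. It contains the dilations of $V$, so $T$-equivariant modules are graded. We write
\[
\mu:V\to q\otimes\mf{g}^*,\qquad Z=\mu^{-1}(0),\qquad\widetilde V=V\oplus(q^{-1}\otimes\mf{g}).
\]
Let $T_G\subset G$ be the diagonal torus, $n$ its rank and $W$ the Weyl group. For a cocharacter $\omega$ of $T_G$, the symbols $U^{\omega\geq0}$, $U^{\omega<0}$, and so on denote sums of weight spaces of a representation $U$. We drop $\omega$ when it is clear.

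A parameter $\theta$ is \textbf{generic} if $\pr{\theta}{\alpha}\neq0$ for $0<\alpha\leq\mbf{v}$. A point is unstable if a $G$-translate of it lies in some $V^{\omega\geq0}$ with $\pr{\theta}{\omega}<0$. For generic $\theta$, the variety $X_\theta=Z^{\theta\text{-}ss}/G$ is smooth and symplectic. It is projective over $X_0=\Spec\mbb{C}[Z]^G$, and $\mc{O}(\theta)$ is ample. We assume it is nonempty, which does not depend on $\theta$. We use three standard facts.
\begin{enumerate}
\item The maps $X_\theta\to X_0$ are semismall \cite{K06}. Hence $\dim X_\theta\times_{X_0}X_{\theta'}\leq\dim X_\theta$.
\item The Kirwan map $H^*_{G\times T}(pt)\to H^*_T(X_\theta)$ is surjective \cite{MN}.
\item For generic $\theta_0$ and $t\neq0$, the group $G$ acts freely on $\mu^{-1}(t\theta_0)$. So all the $X_\theta$ deform to the same affine variety. The specialization of its diagonal is a cycle on $X_\theta\times_{X_0}X_{\theta'}$. It defines a graded isomorphism $\spc:H_T^*(X_\theta)\to H_T^*(X_{\theta'})$ with $\spc(1)=1$, and these isomorphisms are transitive.
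\end{enumerate}

\begin{lem}\label{flat}
Every $X_\theta$ is $T$-equivariantly isomorphic to a quiver variety with flat moment map.
\end{lem}
\begin{proof}
Add a vertex $\infty$ joined to $i$ by $w_i$ arrows, and let $\hat{\mbf{v}}=(\mbf{v},1)$. Let $(\ ,\ )$ be the Cartan form and $\pi(\beta)=1-(\beta,\beta)/2$. If $(\hat{\mbf{v}},e_i)>0$ for some $i\in I$, then $i$ has no loop, and the reflection functor \cite{Maf} gives an isomorphic variety with smaller $\mbf{v}$. So assume $(\hat{\mbf{v}},e_i)\leq0$ for all $i\in I$. The support of $\hat{\mbf{v}}$ is connected because $X_\theta\neq\emptyset$.

By \cite[Theorems 1.1 and 1.2]{CB}, it suffices to show that $\pi(\hat{\mbf{v}})\geq\sum\pi(\beta_t)$ whenever $\hat{\mbf{v}}=\sum\beta_t$ is a sum of dimension vectors of simple modules over the preprojective algebra. Non-isomorphic simple modules have $(\beta,\beta')=-\dim\Ext^1\leq0$, and those with $\pi(\beta)=0$ have $\beta=e_i$. Collect equal terms with $\pi=0$, and write $\hat{\mbf{v}}=\sum n_s\beta_s$, with $n_s=1$ if $\pi(\beta_s)>0$. Join $s\neq t$ by $-(\beta_s,\beta_t)\geq0$ edges. For this loop-free graph $\Gamma$ we have $\pi(\hat{\mbf{v}})-\sum\pi(\beta_s)=\pi_\Gamma(\mbf{n})$, and $(\mbf{n},e_s)_\Gamma\leq0$ whenever $n_s\geq2$.

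The graph is connected. Otherwise $\hat{\mbf{v}}=\gamma+\gamma'$ with $\gamma\neq0$, $\gamma_\infty=0$, and the terms of $\gamma$ orthogonal to those of $\gamma'$. Then $(\gamma,e_i)\leq0$ for every $i$. Indeed, this holds term by term unless $e_i$ is a term of $\gamma$, and in that case $(\gamma,e_i)=(\hat{\mbf{v}},e_i)$. As $(\gamma,\gamma')=0$, we get $(\gamma,e_i)=0$ on the support of $\gamma'$. This fails at a vertex outside the support of $\gamma$ and adjacent to it.

If $(\mbf{n},e_s)_\Gamma>0$, then $n_s=1$, and $s$ is either the only vertex or a leaf attached to a vertex of dimension one. Deleting such a leaf preserves $\pi_\Gamma(\mbf{n})$ and the hypothesis. We end with $\mbf{n}=e_s$ or with $(\mbf{n},\mbf{n})_\Gamma\leq0$. In both cases $\pi_\Gamma(\mbf{n})\geq0$.
\end{proof}

From now on $\mu$ is flat, so $Z$ is a complete intersection.

\subsection{The unstable strata}\label{strata}
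Both $V$ and $\widetilde V$ are spaces of quiver representations. Over any algebraically closed field, their unstable loci have Harder--Narasimhan stratifications \cite{Re}. A stratum of $V$ has the form $G\times_PY$. Here $P$ is the parabolic subgroup with Lie algebra $\mf{g}^{\omega\geq0}$ for some $\omega$ with $\pr{\theta}{\omega}<0$, and $Y$ is the preimage of an open set $Y^0$ under $V^{\geq0}\to V^0$. The proper map $G\times_PV^{\geq0}\to V$ is an isomorphism over the stratum, and the rest of its image lies in deeper strata. No nonzero element of $\mf{g}^{<0}$ annihilates a point of $Y^0$, since there are no maps from higher to lower slope. The same statements hold for $\widetilde V$.

\subsection{Windows}
In this subsection the ground field $k$ is $\mbb{C}$, or $\overline{\mbb{F}}_p$ with $p\gg0$. Consider the zonotope of the $T_G$-weights of $R$, and its width in a direction $\omega$:
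\[
\Sigma=\sum_{w\in R}[0,1]\,w,\qquad\eta_\omega=\sum_{w\in R}|\pr{w}{\omega}|.
\]
The weights of $R$ span, since stable points have trivial stabilizers. All nonzero weights of $\widetilde V$ have the form $\pm x_a$ or $x_a-x_b$. Hence every basis among them is a lattice basis, and every hyperplane spanned by them is normal to some $\omega\in\{0,1\}^n$. Such an $\omega$ restricts on $\Lambda$ to a dimension vector $0<\alpha\leq\mbf{v}$.

It follows that a generic $\theta$ is also generic for $T_G$. It also follows that, for $\delta$ in an alcove, the boundary of $\delta+\Sigma$ contains no lattice point.

\begin{defn}
For $\mc{F}\in D^b_{G\times T}(Z)$, let $\wt(\mc{F})$ be the set of $T_G$-weights of $\Tor_*^{k[V]}(\mc{F},k)$. The \textbf{window} $\mc{W}_{\mf{a}}$ consists of all $\mc{F}$ with $\wt(\mc{F})\subset\delta+\Sigma$ for $\delta\in\mf{a}$.
\end{defn}

Under Koszul duality this is the window of \cite{HLS}; compare \cite{PT}. We need its full faithfulness in positive characteristic too, so we give a proof. It follows \cite{Te,HLS}.

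\begin{prop}\label{faithful}
Let $\mc{F},\mc{F}'\in D^b_{G\times T}(Z)$. Suppose that $\pr{\chi'-\chi}{\omega}<\eta_\omega$ for all $\chi\in\wt(\mc{F})$, $\chi'\in\wt(\mc{F}')$ and all $\omega$ with $\pr{\theta}{\omega}<0$. Then restriction is an isomorphism
\[
\RHom_{Z/G}(\mc{F},\mc{F}')\cong\RHom_{X_\theta}(\mc{F},\mc{F}').
\]
In particular, the restriction functor $\res_\theta:\mc{W}_{\mf{a}}\to D^b_T(X_\theta)$ is fully faithful.
\end{prop}
\begin{proof}
\emph{Step 1.} Let $U$ be a $G$-module whose $\omega$-weights are less than $\eta_\omega$ for all such $\omega$. We claim that $\mc{O}\otimes U$ has the same cohomology on $\widetilde V/G$ and on $\widetilde V^{ss}/G$.

Its local cohomology along a stratum with normal bundle $N$ is filtered by shifts of
\[
R\Gamma\big(Y/P,\ U\otimes\det N\otimes(\mathrm{Sym}^jN^\vee)^\vee\big),\qquad j\geq0.
\]
Along $Y^0$, the $\omega$-weights of $N$ are negative and $\det N$ has weight $-\eta_\omega$. Functions on $Y$ and on the unipotent radical of $P$ have weights $\leq0$. So the cohomology of the unipotent radical has only negative weights. Since $\omega$ is central in the Levi subgroup, the $P$-cohomology vanishes. This proves the claim.

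By the filtration by degrees of generators, $\RHom_{k[V]}(\mc{F},\mc{F}')$ is an iterated extension of shifts of $k[V]\otimes U$ with $U$ as above. So the claim also holds for $\RHom_{k[V]}(\mc{F},\mc{F}')\otimes k[\mf{g}]$.

\emph{Step 2.} Let $k[V]\otimes\wedge\mf{g}$ be the Koszul dg algebra of $\mu$, with odd generators $e_a$. Represent $\mc{F},\mc{F}'$ by equivariant dg modules $F,F'$ which are finite and free over $k[V]$. These are obtained by truncating free resolutions. Let $\xi^a$ be the coordinates on $\mf{g}$. Then $\RHom_{k[Z]}(\mc{F},\mc{F}')$ is computed by
\[
\mc{C}=\Hom_{k[V]}(F,F')\otimes k[\mf{g}],\qquad d=d_0+d_1,\qquad d_1=\sum_a\xi^a[e_a,-],
\]
where $\deg\xi^a=2$ \cite{AB}.

We view $\mc{C}$ as a sheaf on $\widetilde V$, and compute its equivariant hypercohomology by the direct sum total complex of \v{C}ech and Hochschild cochains. Consider the degree which ignores $\xi$. It is bounded below, $d_1$ lowers it, and the other differentials raise it by one. By induction on this degree, a map of total complexes is a quasi-isomorphism if it is one when $d_1$ is omitted. So Step 1 gives
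\[
\RHom_{Z/G}(\mc{F},\mc{F}')=R\Gamma(\widetilde V/G,\mc{C})\cong R\Gamma(\widetilde V^{ss}/G,\mc{C}).
\]
For the same reason, the last term can be computed by a finite \v{C}ech complex on the variety $\widetilde V^{ss}/G$.

\emph{Step 3.} The complex $\mc{C}$ is the Hom complex of two matrix factorizations of $\pr{\mu(x)}{\xi}$. It is therefore acyclic off the critical locus. On that locus, $\xi$ is an endomorphism of the representation $x$, so it preserves the Harder--Narasimhan filtration of $x$. Hence a semistable critical point $(x,\xi)$ has $x$ semistable. We may thus replace $\widetilde V^{ss}$ by $V^{ss}\times\mf{g}$, and we obtain $\RHom_{X_\theta}(\mc{F},\mc{F}')$.
\end{proof}

\section{\textbf{Quantization in positive characteristic}}

Until Subsection \ref{lifting} all varieties and groups are over $k=\overline{\mbb{F}}_p$, with $p\gg0$. We refer to \cite{Ja} for good filtrations and Steinberg modules.

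Put $O=k[Z]$ and $O_0=O^G$, and let $\mf{m}\subset O$ be the ideal of the origin. The modules $k[V]$ and $\wedge^j\mf{g}$ have good filtrations, the latter because $p>\dim G$. By the Koszul resolution, so does $O$. Hence
\begin{equation}\label{good}
H^{>0}(G,O\otimes U)=0\quad\text{if $U$ has a good filtration.}
\end{equation}

\subsection{Quantum Hamiltonian reduction}
Let $D$ be the Weyl algebra of $R$. It is an Azumaya algebra over its centre, which is generated by the $p$-th powers of the linear generators \cite{BMR}. We identify this centre with $k[V]$. Then $G$ acts on it through the Frobenius map $G\to G/G_1\cong G$. Let $\nu:\mf{g}\to D$ be the action by vector fields. The central elements $\nu(\xi)^p-\nu(\xi^{[p]})$ are the components of $\mu$.

A $G$-equivariant $D$-module is \textbf{strongly equivariant} if the differential of the $G$-action is $\nu$. Such a module is a module over $\overline D=D\otimes_{k[V]}O$. For $\lambda\in\Lambda$ set
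\[
P_\lambda=D\otimes_{U(\mf{g})}k_\lambda,\qquad\mc{A}_\lambda=\End_D(P_\lambda)^{op},\qquad A_\lambda=\mc{A}_\lambda^G.
\]
The module $P_\lambda$ is strongly equivariant. The restriction of $\mc{A}_\lambda$ to $X_\theta$ is the quantization with parameter $\lambda$ \cite{BFG}. Since $\mu$ is flat, $D$ is flat over $U(\mf{g})$ and $\mathrm{gr}\,P_\lambda=k[Z]\otimes k_\lambda$. In particular we have the Chevalley--Eilenberg resolution
\begin{equation}\label{CE}
D\otimes\wedge^\bullet\mf{g}\otimes k_\lambda\longrightarrow P_\lambda.
\end{equation}

Let $\widehat O_0$ be the completion of $O_0$ at the origin. A superscript $\wedge$ denotes base change along $O_0\to\widehat O_0$. For example, $O^\wedge=O\otimes_{O_0}\widehat O_0$.

\subsection{Splitting over the quotient stack}

\begin{lem}\label{algebraize}
Let $G$ act on $O^\wedge$ through Frobenius. All modules below are finitely generated and $G$-equivariant.
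\begin{enumerate}
\item Every nonempty closed $G$-stable subset of $\Spec O^\wedge$ contains the origin.
\item If $N$ is reflexive, then $\Hom(M,N)^G=\varprojlim\Hom(M/\mf{m}^j,N/\mf{m}^j)^G$.
\item Every compatible system $(N_j)$ of free $O/\mf{m}^j$-modules comes from a projective $O^\wedge$-module.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Invariants separate disjoint closed $G$-stable subsets, and $\widehat O_0$ is local.

(2) For a finite-dimensional module $U$, the space $(O\otimes U)^G$ is a finitely generated graded $O_0$-module. So $O^\wedge\otimes U$ and its $\mf{m}$-adic completion have the same invariants. The module $\Hom(M,N)$ is a dual module, so it is the kernel of a map $O^\wedge\otimes U\to O^\wedge\otimes U'$. The claim follows by left exactness.

(3) Take $U=N_1\otimes\St_r\otimes\St_r^*$, with its evaluation map onto $N_1$. The obstruction to lifting this map from $N_j$ to $N_{j+1}$ lies in $H^1(G,\Hom(U,N_1)\otimes\mf{m}^j/\mf{m}^{j+1})$. Recall that $\St_r=\St_1\otimes\St_{r-1}^{(1)}$ and that $\St_1$ is injective over $G_1$. So this group equals
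\[
H^1(G/G_1,\ M\otimes\St_{r-1}\otimes\St_{r-1}^*\otimes\mf{m}^j/\mf{m}^{j+1}),\qquad M=\End(N_1\otimes\St_1)^{G_1}.
\]
For $r\gg0$, the module $M\otimes\St_{r-1}$ has a good filtration by Kempf vanishing. Then all the obstructions vanish by \eqref{good}. So the system is a quotient of $(U\otimes O/\mf{m}^j)$. The kernel is a system of the same kind, and repeating the argument gives a presentation. By (2) the presentation is defined over $O^\wedge$. Its cokernel is free at the origin, hence projective by (1).
\end{proof}

Let $S_1=k[R]/(x_1^p,x_2^p,\dots)$ be the truncated polynomial ring. It is strongly equivariant, and $\overline D/\mf{m}=\End(S_1)$.

\begin{prop}\label{splitting}
There is a strongly equivariant $\overline D^\wedge$-module $S$, projective over $O^\wedge$, such that $S/\mf{m}=S_1$ and $\overline D^\wedge=\End_{O^\wedge}(S)$.
\end{prop}
\begin{proof}
An Azumaya algebra over an Artin local ring with residue field $k$ is split. Choose compatible splitting modules $S_j$ for $\overline D/\mf{m}^j$. Let $\widetilde G_j$ be the group of pairs $(g,\phi)$, where $g\in G$ and $\phi$ is a $k$-linear automorphism of $S_j$ such that $\phi a\phi^{-1}=g(a)$ for $a\in D$. It is an extension of $G$ by $(O/\mf{m}^j)^\times$.

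The map $\xi\mapsto(\xi,\nu(\xi))$ is a homomorphism of restricted Lie algebras, and it is equivariant for conjugation by $\widetilde G_j$. So it embeds $G_1$ in $\widetilde G_j$ as a normal subgroup. A strongly equivariant structure on $S_j$ is the same as a homomorphic section of $\widetilde G_j/G_1\to G/G_1$.

The kernel of $\widetilde G_{j+1}/G_1\to\widetilde G_j/G_1$ is the vector group $\mf{m}^j/\mf{m}^{j+1}$. So the obstruction to lifting a section lies in $H^2(G/G_1,\mf{m}^j/\mf{m}^{j+1})$, which vanishes by \eqref{good}. We obtain a compatible system of strongly equivariant modules. By Lemma \ref{algebraize}(3) and (2), the system and its $D$-action come from a projective $O^\wedge$-module $S$. The map $\overline D^\wedge\to\End(S)$ is an isomorphism at the origin, hence everywhere by Lemma \ref{algebraize}(1).
\end{proof}

If $N$ is strongly equivariant, then $G_1$ acts trivially on $\Hom_{\overline D^\wedge}(S,N)$. Thus Morita theory gives an equivalence
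\begin{equation}\label{morita}
\{\text{strongly equivariant }\overline D^\wedge\text{-modules}\}\cong\{G\text{-equivariant }O^\wedge\text{-modules}\}.
\end{equation}
On the right, $G\cong G/G_1$ acts on $O$ in the usual way.

\subsection{The quantization lies in a window}
We say that $\lambda$ is \textbf{$c$-deep} in $\mf{a}$ if $\lambda/p\in\mf{a}$ and each $\pr{\lambda}{\alpha}$, $0<\alpha\leq\mbf{v}$, is at distance more than $c$ from $p\mbb{Z}$.

\begin{prop}\label{sheaves}
For each $\lambda\in\Lambda$ there is a $G\times T$-equivariant maximal Cohen--Macaulay sheaf $\mc{E}_\lambda$ on $Z$ such that $\mc{E}_\lambda^\wedge$ corresponds to $P_\lambda^\wedge$ under \eqref{morita}. Moreover:
\begin{enumerate}
\item $\Ext^{>0}_{Z/G}(\mc{E}_\lambda,\mc{E}_{\lambda'})=0$ for all $\lambda,\lambda'$;
\item if $\lambda$ is $(\dim G)$-deep in $\mf{a}$, then $\mc{E}_\lambda\in\mc{W}_{\mf{a}}$.
\end{enumerate}
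\end{prop}
\begin{proof}
Let $M_\lambda$ be the image of $P_\lambda^\wedge$ under \eqref{morita}. By \eqref{CE}, the projective dimension of $P_\lambda$ over $k[V]$ is at most $\dim G=\operatorname{codim}Z$. So $M_\lambda$ is maximal Cohen--Macaulay, and in particular reflexive.

The forgetful functor from strongly equivariant modules to $G$-modules has the exact left adjoint $U\mapsto(D\otimes_{U(\mf{g})}U)^\wedge$. Therefore
\begin{equation}\label{rigid}
\Ext^j_G(M_\lambda,M_{\lambda'})=H^j(G,P_{\lambda'}\otimes k_{-\lambda})^\wedge=0\qquad(j>0),
\end{equation}
by \eqref{good} applied to $\mathrm{gr}\,P_{\lambda'}$.

We next construct the $T$-action, using Vologodsky's rigidity argument from \cite{BF}. Let $H_j$ be the algebraic group of pairs $(t,\phi)$, where $t\in T$ and $\phi$ is a $G$-linear, $t$-semilinear automorphism of $M_\lambda/\mf{m}^j$. The pullback of $M_\lambda$ by an infinitesimal point of $T$ is a deformation of $M_\lambda$, so it is trivial by \eqref{rigid}. The image of $H_j\to T$ thus contains the formal neighbourhood of $1$, and so it is all of $T$.

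Replace $H_j$ by the stable image of the $H_l$, $l\geq j$. The transition maps become surjective, with unipotent kernels. Choosing maximal tori compatibly, we get a torus $T'$ which maps onto $T$ and acts on all the $M_\lambda/\mf{m}^j$. Decompose by the classes of $T'$-weights modulo characters of $T$, and twist each summand by a character. This gives an action of $T$.

Let $\mc{E}_\lambda$ be the sum of the weight spaces of $\varprojlim M_\lambda/\mf{m}^j$. It is graded and maximal Cohen--Macaulay at the origin, hence everywhere. Lemma \ref{algebraize}(2) gives $\mc{E}_\lambda^\wedge\cong M_\lambda$. Now (1) follows from \eqref{rigid}, because a graded $O_0$-module with zero base change is zero.

For (2), note that the $\mf{m}$-adic completion of $S$ is $T_G$-equivariantly free on $S_1$. Computing $\Tor^{k[V]}_j(P_\lambda,k)$ from \eqref{morita} and from \eqref{CE}, we get an isomorphism of $T_G$-modules
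\[
S_1\otimes\Tor_j^{k[V]}(\mc{E}_\lambda,k)^{(1)}\cong S_1\otimes H_j(\mf{g},S_1^*\otimes k_\lambda).
\]
Cancel the character of $S_1$. Then every $\chi\in\wt(\mc{E}_\lambda)$ satisfies
\[
p\chi=\lambda+\sum_{w\in R}n_ww+\gamma,\qquad0\leq n_w\leq p-1,
\]
for some weight $\gamma$ of $\wedge^\bullet\mf{g}$. If $\pm\omega\in\{0,1\}^n$, then $|\pr{\gamma}{\omega}|\leq\dim G$. So the integer $\pr{\chi}{\omega}-\max_\Sigma\omega$ is at most $(\pr{\lambda}{\omega}+\dim G)/p$. By deepness it is at most $\pr{\lambda}{\omega}/p$. These inequalities say that $\chi\in\lambda/p+\Sigma$.
\end{proof}

\subsection{Derived localization}
The restriction $E_{\lambda,\theta}$ of $\mc{E}_\lambda$ to the smooth variety $X_\theta$ is a vector bundle. By \eqref{morita}, its dual splits $\mc{A}_\lambda$ on $X_\theta^\wedge$. The algebra $B_\lambda=\End_{Z/G}(\mc{E}_\lambda)$ satisfies $B_\lambda^\wedge=(A_\lambda^\wedge)^{op}$. So the equivalence \eqref{BK} is the completion of the functor
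\begin{equation}\label{tilt}
E_{\lambda,\theta'}\otimes^L_{B_\lambda}\RHom(E_{\lambda,\theta},-),
\end{equation}
and derived localization is the following statement.

\begin{thm}\label{localization}
There is a constant $C$, independent of $p$, with the following property. If $\lambda$ is $C$-deep in an alcove, then $E_{\lambda,\theta}$ is a tilting generator with endomorphism algebra $B_\lambda$, for every generic $\theta$.
\end{thm}
\begin{proof}
By Propositions \ref{faithful} and \ref{sheaves}, only generation remains to be proved. There are finitely many chambers, so we fix $\theta$ and write $E_\lambda=E_{\lambda,\theta}$. Put $d=\dim X_\theta+1$.

After replacing $\theta$ by a multiple, Serre vanishing over $\mbb{Q}$ gives a dilation-equivariant exact sequence on $X_\theta$,
\begin{equation}\label{classical}
\mc{O}(-m_d\theta)^{r_d}\to\cdots\to\mc{O}(-m_1\theta)^{r_1}\to\mc{O}\to0,\qquad m_1=1,\quad1\leq m_j\leq M.
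\end{equation}
We can arrange that the image $K_{j-1}$ of the $j$-th map satisfies $H^{>0}(K_{j-1}(m_j\theta))=0$. Fix such a sequence for $-\theta$ as well. Both reduce modulo every $p\gg0$ with the same properties.

We quantize \eqref{classical}, for an arbitrary $\lambda$. Let $D_h$ be the graded Weyl algebra with $[\partial,x]=h$. It is finite over its centre $k[V][h]$. Consider graded $G$-equivariant coherent $D_h$-modules $N$ on $V^{ss}\times\mbb{A}^1$ which have no $h$-torsion and on which $\nu(\xi)$ acts as $h\xi$. For such $N$, the reduction $N/h$ is a coherent sheaf on $X_\theta$.

The Rees module $P_{\lambda,h}$ is of this kind, with reduction $\mc{O}(\lambda)$. It is Cohen--Macaulay, hence locally free of positive rank on $Z^{ss}\times\mbb{A}^1$. In particular $E_\lambda$ has positive rank.

Maps $P_{\lambda,h}\to N$ are invariant sections of $N\otimes k_{-\lambda}$. The first equivariant cohomology group of $N\otimes k_{-\lambda}$ is a finitely generated graded $O_0[h]$-module, by the Hochschild--Serre sequence for $G_1$ and properness over $X_0$. If $H^1(X_\theta,(N/h)(-\lambda))=0$, then $h$ acts surjectively on this group, so the group vanishes. In that case every map $\mc{O}(\lambda)\to N/h$ lifts to $P_{\lambda,h}\to N$.

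A lift of a surjection is surjective, because every nonempty closed conical subset of $X_\theta\times\mbb{A}^1$ meets $h=0$. Its kernel is again a module of the same kind. So we can lift the twist of \eqref{classical} by $\mc{O}(\lambda)$ one step at a time. Setting $h=1$ and applying \eqref{morita}, we get an exact sequence on $X_\theta^\wedge$:
\begin{equation}\label{quantum}
E_{\lambda-m_d\theta}^{r_d}\to\cdots\to E_{\lambda-\theta}^{r_1}\to E_\lambda\to0.
\end{equation}

The group $\Ext^d$ between vector bundles on $X_\theta^\wedge$ vanishes. This has two consequences.
\begin{enumerate}
\item[(a)] For every $\lambda$, the bundle $E_\lambda$ lies in the thick subcategory generated by $E_{\lambda-\theta},\dots,E_{\lambda-M\theta}$.
\item[(b)] If all parameters in \eqref{quantum} are $(\dim G)$-deep in one alcove, then its last map splits. Indeed, there are then no higher extensions between its terms, so the extension class embeds in an $\Ext^d$.
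\end{enumerate}

Now take $C$ so large that $\lambda+m\theta$ is $(\dim G)$-deep in the alcove of $\lambda$ for $|m|\leq2M$. Apply (b) on $X_{-\theta}^\wedge$ to the parameter $\lambda-\theta$. By Proposition \ref{faithful}, $\mc{E}^\wedge_{\lambda-\theta}$ is a summand of a sum of copies of $\mc{E}^\wedge_\lambda$. Iterating, the same holds for $\mc{E}^\wedge_{\lambda-m\theta}$ with $1\leq m\leq M$.

By (a) and induction, the thick subcategory generated by $E_\lambda$ on $X_\theta^\wedge$ contains $E_{\lambda+m\theta}$ for all $m\geq0$. In particular it contains $E_{\lambda+pm\theta}=E_\lambda\otimes\mc{O}(m\theta)$ for $m\geq0$. The Koszul complex of generating sections of $\mc{O}(\theta)$ extends this to all $m\in\mbb{Z}$. Since $\mc{O}(\theta)$ is ample, $E_\lambda$ is a generator on $X_\theta^\wedge$.

A graded complex on $X_\theta$ which vanishes on $X_\theta^\wedge$ is zero. So the grading shifts of $E_\lambda$ generate the graded derived category of $X_\theta$. That category contains all the $\mc{O}(m\theta)$, so $E_\lambda$ is a generator on $X_\theta$.
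\end{proof}

\subsection{Lifting to characteristic zero}\label{lifting}
Let $\mbb{W}$ be the ring of Witt vectors of $k$, and fix an embedding $\mbb{W}\subset\mbb{C}$.

\begin{thm}\label{comparison}
Let $\lambda$ be $C$-deep in $\mf{a}$. Then $\mc{E}_\lambda$ lifts to $\mbb{W}$. The resulting complex sheaf $\mc{E}$ lies in $\mc{W}_{\mf{a}}$, has no higher self-extensions on $Z/G$, and restricts to a tilting generator on each $X_\theta$. The functors $\res_\theta:\mc{W}_{\mf{a}}\to D^b_T(X_\theta)$ are equivalences, and the lift of \eqref{tilt} is
\[
\Phi^{\mf{a}}_{\theta',\theta}:=\res_{\theta'}\circ\res_\theta^{-1}.
\]
\end{thm}
\begin{proof}
Since $\Ext^2_{Z/G}(\mc{E}_\lambda,\mc{E}_\lambda)=0$, the sheaf lifts equivariantly to all the rings $\mbb{W}/p^j$. Taking the limit in each degree gives a $\mbb{W}$-flat equivariant sheaf on $Z_{\mbb{W}}$. Its $\Tor$ and $\Ext$ groups are finite over $\mbb{W}$ in each degree. So the window condition and the vanishing of extensions pass to the lift by Nakayama's lemma.

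A nonempty closed conical subset of $X_{\theta,\mbb{W}}$ meets the special fibre, because the fixed locus of the dilations is proper over $\mbb{W}$. Hence the restriction $E$ of the lift is locally free. Let $B$ be the endomorphism algebra of the lift. For the same reason, the map $E\otimes_B^L\RHom(E,F)\to F$ is an isomorphism for $F=\mc{O}(m\theta)$, since it is one on the special fibre. So $E$ is a generator over $\mbb{C}$.

By Proposition \ref{faithful}, $E$ is tilting and $\res_\theta$ is fully faithful. The image of $\res_\theta$ is thick and contains all twists of $E$ by characters of $T$, so it is everything. The inverse functor is $\mc{E}\otimes^L_B\RHom(E,-)$, which gives the last claim.
\end{proof}

Every alcove contains a $C$-deep parameter once $p$ is large. From now on we work over $\mbb{C}$.

\section{\textbf{Dubrovin connection over the quiver varieties}}

\subsection{The fundamental solution}
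By \cite[Theorem 10.2.1]{MO}, quantum multiplication by $c_1(\chi):=c_1(\mc{O}(\chi))$ is a rational function of $z$, regular on $\mc{K}$. It raises cohomological degree by two. Equation \eqref{qde} has the fundamental solution
\[
\Psi_\theta(\zeta)=(1+O(z))\,e^{c_1(\zeta)}
\]
for $\re\zeta$ far inside the chamber of $\theta$. This solution continues to each tube $\Omega_{\mf{a}}$, and it is holomorphic in the equivariant parameters $\varepsilon\in\mathrm{Lie}\,T$ near $0$. On $\widehat H_\theta=\prod_jH_T^{2j}(X_\theta)$ it acts as the identity plus terms which raise degree. Following \cite{Ir}, put
\[
\mf{s}_\theta(F)=\Psi_\theta\big(\widehat\Gamma\Ch(F)\big),\qquad\widehat\Gamma=\prod\Gamma(1+y),\qquad\Ch=(2\pi i)^{\deg/2}\mathrm{ch},
\]
where $y$ runs over the Chern roots of the tangent bundle. A star denotes the adjoint for the equivariant Poincar\'e pairing.

\subsection{Vertex functions with descendants}
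Let $\tau\in H^*_{G\times T}(pt)$. We view it as a $W$-invariant polynomial in $x\in\mathrm{Lie}\,T_G$ and $\varepsilon$. Consider quasimaps $\mbb{P}^1\to Z/G$ which send $\infty$ into $X_\theta$. Rotation of $\mbb{P}^1$ acts on them, with equivariant parameter $u$. The fixed loci are
\[
F_d=(Z^{ss}\cap V^{d\geq0})/P_d,
\]
where $d$ is a dominant cocharacter and $P_d$ is its parabolic subgroup. Insert $\tau$ at $0\in\mbb{P}^1$ and define
\[
I_\theta[\tau]=e^{c_1(\zeta)}\sum_dz^d\,\mathrm{ev}_{\infty*}\Big(\frac{\tau(x+du)\cap[F_d]^{vir}}{e(N^{vir})}\Big)\Big|_{u=-1}.
\]
Each coefficient is expanded in $u^{-1}$ before specializing, and so lies in $\widehat H_\theta$.

\begin{prop}\label{mirror}
There are a scalar series $f_\theta(z)$ and series $\hat\tau_\theta=\tau|_{X_\theta}+O(z)$ such that
\[
I_\theta[\tau]=e^{\hbar f_\theta}\,\Psi_\theta^*(\hat\tau_\theta).
\]
We have $\hat1_\theta=1$. If $\tau$ has cohomological degree at most $2j$, then $\hat\tau_\theta$ has coefficients in $H_T^{\leq2j}(X_\theta)$.
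\end{prop}
\begin{proof}
We keep the variable $u$ and omit the factor $e^{c_1(\zeta)}$. Let $\hat\tau$ be the capped vertex with descendant $\tau$, which is the same count taken with quasimaps relative to $\infty$. Its evaluation map is proper and its virtual dimension is $\dim X_\theta$. So its coefficients lie in $H_T^*(X_\theta)[u]$ and have the degree of $\tau$.

Let $S^{0+}(u)$ be the two-point descendant operator of stable quasimaps. Localization gives $\hat\tau=S^{0+}(-u)^*I[\tau]$, and $S^{0+}(-u)^*=S^{0+}(u)^{-1}$; see \cite[\S5]{CK} and \cite[\S7]{O15}. Thus $I[\tau]=S^{0+}(u)\hat\tau$.

In the family $\mu^{-1}(\mbb{C}\theta_0)\to\mbb{C}$, all quasimaps of nonzero degree lie over $0$. The base has weight $\hbar$. So, by the self-intersection formula, the terms of $I[1]$ with $d\neq0$ are divisible by $\hbar$. By homogeneity,
\[
I[1]=1-\hbar f_\theta(z)/u+O(u^{-2})
\]
for a scalar series $f_\theta$. In particular $\hat1=1$.

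Zhou's wall-crossing theorem \cite{Zh} applies because $Z$ is a complete intersection, and its proof is $T$-equivariant. It states that the genus zero stable quasimap invariants with at least two markings are the Gromov--Witten invariants with extra insertions of $[uI[1]-u]_+$ at $u=-\psi$. Here this class is $-\hbar f_\theta\cdot1$. By the string equation, $S^{0+}(u)=e^{-\hbar f_\theta/u}S^{GW}(u)$. Finally $e^{c_1(\zeta)}S^{GW}(-1)=\Psi_\theta^*$.
\end{proof}

Below, $w\in V$ runs over the $T_G\times T$-weights of $V$, and $\beta\in\mf{g}$ runs over all weights of $\mf{g}$, including the $n$ zero weights. They are linear functions of $(x,\varepsilon)$. For a cocharacter $d$ we write $w_d=w-\pr{w}{d}$ and $\beta_d=\beta-\pr{\beta}{d}$. The next lemma is the usual abelianization formula; compare \cite{We}.

\begin{lem}\label{abelian}
For every $W$-invariant power series $f(x,\varepsilon)$,
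\[
\int_{X_\theta}\widehat\Gamma f\,I_\theta[\tau]=\frac1{|W|}\sum_{d\in\mbb{Z}^n}\int_{V\git_\theta T_G}f\,e^{\pr{\zeta}{x-d}}\,\tau(x-d)\,
\frac{\prod_{w\in V}w\,\Gamma(w_d)}{\prod_{\beta\in\mf{g}}\Gamma(\hbar+\beta_d)\prod_{\beta\neq0}\Gamma(\beta_d)}.
\]
\end{lem}
\begin{proof}
The virtual tangent space is the cohomology on $\mbb{P}^1$ of the bundle associated with $V-\mf{g}-q\otimes\mf{g}^*$. At $u=-1$, a Chern root $y$ of degree $l$ contributes to $1/e(N^{vir})$ the factor
\[
\Gamma(y-l)/\Gamma(y)\quad(l\geq0),\qquad\qquad\Gamma(y-l)/\Gamma(y+1)\quad(l<0).
\]
For the two negative summands, the contribution is the inverse of this factor.

The class $[F_d]^{vir}$ pushes forward to $V^{ss}/P_d$ as
\[
\prod_{\pr{w}{d}<0}w\prod_{\pr{\beta}{d}\geq0}(\hbar+\beta).
\]
Let $W_d$ be the stabilizer of $d$. Martin's integration formula \cite{Mar,HP} reads
\[
\int_{V^{ss}/P_d}\phi=\frac1{|W_d|}\int_{V\git_\theta T_G}\phi\prod_{\beta\neq0,\ \pr{\beta}{d}\geq0}\beta.
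\]
Multiply these factors by $\widehat\Gamma$, use $\Gamma(1+y)=y\Gamma(y)$, and sum over the $W$-orbit of $d$.
\end{proof}

\section{\textbf{Mellin--Barnes integrals}}

\subsection{The integral of a window object}
Let $\mc{F}\in\mc{W}_{\mf{a}}$. Let $s_{\mc{F}}(x,\varepsilon)$ be the character of $\sum_j(-1)^j\Tor_j^{\mbb{C}[V]}(\mc{F},\mbb{C})$ at $e^{2\pi i(x,\varepsilon)}$. Take $\varepsilon$ small and such that the $T$-weights of $V$ have positive real parts. With $c=(2\pi ie^{-\pi i\hbar})^{-\dim G}$, define
\begin{equation}\label{MB}
\MB(\tau,\mc{F})=\frac{c}{|W|}\int_{i\mbb{R}^n}\frac{dx}{(2\pi i)^n}\,e^{\pr{\zeta}{x}}\,\tau\,s_{\mc{F}}\,
\frac{\prod_{w\in V}\Gamma(w)\prod_{\beta\in\mf{g}}\Gamma(1+\beta-\hbar)}{\prod_{\beta\neq0}\Gamma(\beta)}.
\end{equation}
This integral does not involve $\theta$.

\begin{lem}\label{converge}
The integral converges for $\zeta\in\Omega_{\mf{a}}$. After multiplication by a fixed product of linear forms in $\varepsilon$, it extends holomorphically to a neighbourhood of $\Omega_{\mf{a}}\times\{0\}$.
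\end{lem}
\begin{proof}
At $x=iy$, Stirling's formula bounds the ratio of Gamma functions by a polynomial times $\exp(-\pi\sum_{w\in R}|\pr{w}{y}|)$. A weight $\chi$ of $s_{\mc{F}}$, together with $e^{\pr{\zeta}{x}}$, contributes $\exp(-\pr{\im\zeta+2\pi\chi}{y})$. The product decays exponentially when $\chi+\im\zeta/2\pi$ is interior to $\Sigma-\kappa/2$. By \eqref{tube}, this is the window condition.

Write the integrand as $F/\prod_{w\in V}w$, with $F$ holomorphic for small $\re x$ and $\varepsilon$. Expand $1/\prod w$ in partial fractions. The coefficients are constants divided by products of linear forms in $\varepsilon$. In each remaining denominator, the distinct factors $w$ have linearly independent $x$-parts. For each term, move the contour by a small real vector on which these $w$ are positive. The resulting integral is holomorphic at $\varepsilon=0$.
\end{proof}

\subsection{Two lemmas on residues}
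The first lemma is the known residue expansion for a torus; see \cite{AL}. We include a proof of the form that we need.

\begin{lem}\label{toric}
Let $w_1,\dots,w_N$ be the nonzero $T_G$-weights of $\widetilde V$, and let $m_j$ be generic numbers with $\re m_j>0$. Let $\zeta\in\mbb{C}^n$ satisfy $|\pr{\im\zeta}{y}|<\frac\pi2\sum|w_j(y)|$ for real $y\neq0$. If $\re\zeta$ is far inside the chamber of $\theta$, then
\[
M(\zeta):=\int_{i\mbb{R}^n}\frac{dx}{(2\pi i)^n}\,e^{\pr{\zeta}{x}}\prod_j\Gamma(w_j(x)+m_j)=\sum_B\phi_B(\zeta).
\]
Here $B$ runs over the bases among the $w_j$ whose cone contains $\theta$, and
\[
\phi_B=\sum_{l\in\mbb{Z}_{\geq0}^B}e^{\pr{\zeta}{x_{B,l}}}\prod_{j\in B}\frac{(-1)^{l_j}}{l_j!}\prod_{j\notin B}\Gamma(w_j(x_{B,l})+m_j),
\]
where $x_{B,l}$ is defined by $w_j(x_{B,l})+m_j=-l_j$ for $j\in B$.
\end{lem}
\begin{proof}
The integral solves the GKZ system of the configuration Gale dual to the $w_j$ \cite[\S3]{Be}. The $\phi_B$ are multiples of the $\Gamma$-series of the unimodular triangulation defined by $\theta$. For generic $m$ they converge and form a basis of solutions \cite{GKZ}. So $M=\sum c_B(m)\phi_B$, with $c_B$ analytic in $m$.

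Fix $B$ and put $m'_j=m_j+w_j(x_{B,0})$. It suffices to compute $c_B$ for real $m$ with $m'_j>0$ for all $j\notin B$. For real $\zeta$, Fourier inversion gives
\[
e^{-\pr{\zeta}{x_{B,0}}}M(\zeta)=\int_{y_j>0}e^{-\sum_jy_j}\prod_{j\notin B}y_j^{m'_j}\frac{dy_j}{y_j},
\]
where the $y_j$ with $j\in B$ are determined by $\sum_jw_j\log y_j=-\zeta$. Let $\zeta\to\infty$ along a generic ray in the chamber. Then $y_j\to0$ for $j\in B$, so the integral tends to $\prod_{j\notin B}\Gamma(m_j')$. Along this ray, all exponents in all the series are distinct. Hence $c_B=1$.
\end{proof}

The second lemma removes the poles of the factors $\Gamma(1+\beta-\hbar)$. Let $\mc{I}_\theta\subset\mbb{C}[[x,\varepsilon]]$ be the ideal generated by the Euler classes $e(\widetilde V^{\omega<0})$ with $\pr{\theta}{\omega}<0$. Let $\Delta$ be the product of the positive roots.

\begin{lem}\label{hall}
Let $\mc{F}\in D^b_{G\times T}(Z)$, and let $f$ be a $W$-invariant power series which restricts to $\Ch(\mc{F}|_{X_\theta})$. Then
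\[
\Delta\cdot\Big(s_{\mc{F}}-f\prod_{\beta\in\mf{g}}\big(1-e^{-2\pi i(\hbar+\beta)}\big)\Big)\in\mc{I}_\theta.
\]
\end{lem}
\begin{proof}
The product over $\beta$ is $s_{\mc{O}_Z}$. By equivariant Riemann--Roch, the bracket is the pushforward to $V$ of a completed Borel--Moore class on $Z$ which vanishes on $Z^{ss}$. So each of its homogeneous components comes from the unstable locus of $Z$.

Consider a stratum $G\times_PY$ of $V$, as in Subsection \ref{strata}. The map $Z\cap Y\to Z\cap Y^0$ is an iterated affine bundle. Indeed, we can solve $\mu=0$ one $\omega$-weight $j>0$ at a time. The equation in weight $j$ is affine in $V^j$, with linear part $d\mu:V^j\to(\mf{g}^*)^j$ at a point of $Y^0$. This map is onto, because its transpose $\mf{g}^{-j}\to V^{-j}$ is injective.

So every equivariant Borel--Moore class on the stratum of $Z$ is pulled back from $Z\cap Y^0$. Extend the class there to a class $b$ on $Z\cap V^0$. This is possible because all the classes involved are algebraic: we may run the whole argument in equivariant Chow groups. Pull $b$ back to $(Z\cap V^0)\times V^{>0}$, intersect with the zero locus of the section $\mu$ of $q\otimes(\mf{g}^*)^{>0}$, and push forward from $G\times_P(Z\cap V^{\geq0})$. The result restricts to the given class on the stratum, and is otherwise supported on deeper strata. By induction on the strata, such classes span the Chow groups of the unstable locus.

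By localization on $G/P$, the pushforward of such a class to $V$ is a sum of $W$-translates of
\[
b\cdot\frac{e(V^{<0})\,e(q\otimes(\mf{g}^*)^{>0})}{e(\mf{g}^{<0})}=\pm\,b\cdot\frac{e(\widetilde V^{<0})}{e(\mf{g}^{<0})},
\]
where $b$ now denotes its image in the cohomology of $V^0$. Multiplication by $\Delta$ clears the denominators.
\end{proof}

\subsection{Expansion at a large volume limit}

\begin{prop}\label{expansion}
Let $\mc{F}\in\mc{W}_{\mf{a}}$, and let $\zeta\in\Omega_{\mf{a}}$ have real part far inside the chamber of $\theta$. Then
\[
\MB(\tau,\mc{F})=\int_{X_\theta}I_\theta[\tau]\,\widehat\Gamma\Ch(\mc{F}|_{X_\theta})
\]
as expansions at $\varepsilon=0$. The series in $z$ on the right converges in each degree.
\end{prop}
\begin{proof}
We have $1/(\Gamma(\beta)\Gamma(-\beta))=-\beta\sin(\pi\beta)/\pi$. So \eqref{MB} is a finite combination of $\zeta$-derivatives of the integrals of Lemma \ref{toric}, at imaginary shifts of $\zeta$. Each of them converges, by the estimate in Lemma \ref{converge}.

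First give the coordinates of $\widetilde V$ independent small generic equivariant parameters. By unimodularity, each pole $x_{B,l}$ is close to $-d$ for some $d\in\mbb{Z}^n$. A basis $B$ contributes near $-d$ exactly when it consists of weights of
\[
\widetilde V_d=V^{d\geq0}\oplus(q^{-1}\otimes\mf{g}^{d>0}).
\]
These bases are the fixed points of the smooth toric variety $Y_d=\widetilde V_d\git_\theta T_G$. Since $s_{\mc{F}}(x-d)=s_{\mc{F}}(x)$, the localization formula gives
\begin{equation}\label{clusters}
\MB=\frac c{|W|}\sum_d\int_{Y_d}e(\widetilde V_d)\,e^{\pr{\zeta}{x-d}}\,\tau(x-d)\,s_{\mc{F}}\,
\frac{\prod_{w}\Gamma(w_d)\prod_{\beta}\Gamma(1+\beta_d-\hbar)}{\prod_{\beta\neq0}\Gamma(\beta_d)}.
\end{equation}
Each integrand is holomorphic at the origin, because $e(\widetilde V_d)$ cancels the poles.

We now specialize the parameters. The variety $Y_d$ is proper over its affine quotient, and invariant monomials on $\widetilde V_d$ involve only coordinates of $V$. So the poles of all the terms are cleared by one product $\Pi$ of weights of invariant monomials on $V$. This product does not vanish for our $\varepsilon$. After multiplication by a larger product of linear forms, the series converges uniformly near the origin. By the maximum principle, it already does so after multiplication by $\Pi$. Hence \eqref{clusters} holds $T$-equivariantly, and can be expanded in $\varepsilon$ term by term.

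The function $1/\prod_{\beta\neq0}\Gamma(\beta_d)$ is divisible by $\Delta$. If $\pr{\theta}{\omega}<0$, the tautological section of $\widetilde V^{\omega<0}$ has no zeros on $Y_d$. So $\mc{I}_\theta$ restricts to zero on $Y_d$. By Kirwan surjectivity and Lemma \ref{hall}, we may therefore replace $s_{\mc{F}}$ by $f\prod_\beta(1-e^{-2\pi i(\hbar+\beta)})$. The reflection formula gives
\[
c\prod_{\beta\in\mf{g}}\Gamma(1+\beta_d-\hbar)\big(1-e^{-2\pi i(\hbar+\beta)}\big)=\prod_{\beta\in\mf{g}}\Gamma(\hbar+\beta_d)^{-1}.
\]
The factor $e(q^{-1}\otimes\mf{g}^{d>0})$ of $e(\widetilde V_d)$ is now no longer needed to cancel poles. It is the class of the subvariety $V^{d\geq0}\git_\theta T_G\subset Y_d$. Pushing forward from this subvariety to $V\git_\theta T_G$ multiplies by $e(V^{d<0})$. The result is the right side of Lemma \ref{abelian}.
\end{proof}

\section{\textbf{Monodromy of the Dubrovin connection and derived equivalences}}

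\subsection{Transport along a tube}
Fix $\mf{a},\theta,\theta'$, and write $\Phi=\Phi^{\mf{a}}_{\theta',\theta}$.

\begin{lem}\label{leading}
There is an $H_T^*(pt)$-linear map $\varphi:\widehat H_\theta\to\widehat H_{\theta'}$ such that $\varphi(\widehat\Gamma\Ch F)=\widehat\Gamma\Ch(\Phi F)$. The differences $\varphi-\spc$ and $\varphi^*-\spc^*$ raise degree.
\end{lem}
\begin{proof}
By Theorem \ref{comparison}, $\Phi$ has the Fourier--Mukai kernel $E_{\theta'}\boxtimes^L_BE_\theta^\vee$. It is supported on $X_\theta\times_{X_0}X_{\theta'}$, which is proper over both factors and has dimension at most $\dim X_\theta$. Riemann--Roch gives $\varphi$. It also shows that $\varphi$ and $\varphi^*$ do not lower degree, and that their leading terms are given by the $(\dim X_\theta)$-dimensional cycle of the kernel.

Since $\mc{E}$ has no higher self-extensions, it deforms to a graded sheaf on $\mu^{-1}(\mbb{C}\theta_0)$, and $B$ deforms flatly with it. So the kernel deforms too. Over $t\neq0$ both varieties equal the same affine variety, and the deformed algebra is the endomorphism algebra of a vector bundle on it. There the kernel is the structure sheaf of the diagonal. So the cycle of the kernel at $t=0$ is the specialization of the diagonal.
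\end{proof}

\begin{thm}\label{transport}
There is a linear form $\rho$ on $\Lambda_{\mbb{C}}$ such that $c_1(\chi)|_{X_{\theta'}}=\spc(c_1(\chi))+\hbar\pr{\chi}{\rho}$. We have $c_1(\Phi\,\mc{O})=m\hbar$ for an integer $m$. On $\Omega_{\mf{a}}$,
\begin{equation}\label{final}
\mf{s}_{\theta'}(q^{-m}\Phi F)=e^{\hbar\pr{\zeta}{\rho}}\spc\big(\mf{s}_\theta(F)\big)\qquad\text{for all }F\in K_T(X_\theta).
\end{equation}
\end{thm}
\begin{proof}
Both sides are holomorphic at $\varepsilon=0$, so we may work in $\widehat H_{\theta'}$.

Every $F\in D^b_T(X_\theta)$ extends to some $\mc{F}\in\mc{W}_{\mf{a}}$, and $\mc{F}|_{X_{\theta'}}=\Phi F$. By Proposition \ref{expansion}, the single function $\MB(\tau,\mc{F})$ on $\Omega_{\mf{a}}$ has the two expansions
\[
\int_{X_\theta}I_\theta[\tau]\,\widehat\Gamma\Ch F\qquad\text{and}\qquad\int_{X_{\theta'}}I_{\theta'}[\tau]\,\varphi(\widehat\Gamma\Ch F).
\]
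The classes $\Ch F$ span the localized cohomology, by Kirwan surjectivity. So Lemma \ref{converge} shows that $I_\theta[\tau]$ and $I_{\theta'}[\tau]$ continue holomorphically to $\Omega_{\mf{a}}$ in each degree. They stay non-localized, since this is a linear condition which holds on an open set. On $\Omega_{\mf{a}}$ we have
\begin{equation}\label{Imatch}
I_\theta[\tau]=\varphi^*I_{\theta'}[\tau].
\end{equation}
Proposition \ref{mirror} with $\tau=1$ now shows that $f_\theta$ and $f_{\theta'}$ converge and continue to $\Omega_{\mf{a}}$. The same then follows for $\hat\tau_\theta$ and $\hat\tau_{\theta'}$, and their degree bounds persist. Put
\[
r=f_\theta-f_{\theta'},\qquad N=e^{-\hbar r}(\Psi_\theta^*)^{-1}\varphi^*\Psi_{\theta'}^*.
\]
Then \eqref{Imatch} says that $N\hat\tau_{\theta'}=\hat\tau_\theta$ for all $\tau$.

Near the large volume limit of $X_{\theta'}$, the classes $\hat\tau_{\theta'}$ with $\deg\tau\leq2j$ span $H_T^{\leq2j}(X_{\theta'})$, again by Kirwan surjectivity. So $N$ maps $H_T^{\leq2j}$ into $H_T^{\leq2j}$ for every $j$. On the other hand, $N-\spc^*$ raises degree, by Lemma \ref{leading}. Therefore $N=\spc^*$. Taking adjoints, we obtain
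\begin{equation}\label{almost}
\Psi_{\theta'}\,\varphi=e^{\hbar r}\spc\Psi_\theta.
\end{equation}

It remains to find $r$. Differentiating \eqref{almost} gives
\[
c_1(\chi)*_z\spc(\gamma)=\spc\big(c_1(\chi)*_z\gamma\big)+\hbar\,(\partial_\chi r)\spc(\gamma).
\]
Take $\gamma=1$. Since $\spc(1)=1$ is the unit of the quantum product, $\partial_\chi r$ is constant. So $r=\pr{\zeta}{\rho}+r_0$, with $\rho$ as in the statement.

Now apply \eqref{almost} to $\widehat\Gamma$ and compare terms of degree two. The degree two part of $\Psi(1)$ is $c_1(\zeta)$. The tangent bundles of both varieties have $c_1=\hbar\dim X_\theta/2$. What remains is $\hbar r_0=2\pi i\,c_1(\Phi\,\mc{O})$. At a $T$-fixed point, $c_1(\Phi\,\mc{O})$ is a character of $T$, and $q$ is a primitive character. Hence $r_0=2\pi im$ with $m\in\mbb{Z}$. Since $\Ch(q)=e^{2\pi i\hbar}$, this proves \eqref{final}.
\end{proof}

\subsection{The monodromy representation}
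Let $\widetilde{\mc{K}}\subset\Lambda_{\mbb{C}}$ be the preimage of $\mc{K}$. It contains the tubes $\Omega_{\mf{a}}$. It also contains the convex regions $U_\theta$ on which $\re\zeta$ lies in the chamber of $\theta$. The complement of all these sets has real codimension two. So every path from $U_\theta$ to itself is homotopic to a chain
\begin{equation}\label{chain}
U_{\theta_0},\ \Omega_{\mf{a}_1},\ U_{\theta_1},\ \dots,\ \Omega_{\mf{a}_l},\ U_{\theta_l},\qquad\theta_0=\theta_l=\theta.
\end{equation}
A loop $\gamma$ in $\mc{K}$ lifts to such a chain, running from a point $\zeta$ to $\zeta+2\pi i\chi$ with $\chi\in\Lambda$. Let $\overline\Phi=q^{-m}\Phi$ be the equivalence normalized by $c_1(\overline\Phi\,\mc{O})=0$, and set
\[
\Phi_\gamma=\mc{O}(\chi)\otimes\big(\overline\Phi^{\mf{a}_l}_{\theta_l,\theta_{l-1}}\circ\cdots\circ\overline\Phi^{\mf{a}_1}_{\theta_1,\theta_0}\big).
\]
By Theorem \ref{comparison}, the $j$-th factor is the normalized equivalence \eqref{BK} for any $\lambda$ which is $C$-deep in $\mf{a}_j$.

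\begin{thm}\label{main}
Up to isomorphism, $\Phi_\gamma$ depends only on the class of $\gamma$. These functors define an action of $\pi_1(\mc{K})$ on $D^b_T(X_\theta)$ by isomorphism classes of autoequivalences. The analytic continuation of $\mf{s}_\theta(F)$ along $\gamma$ is $\mf{s}_\theta(\Phi_\gamma F)$.
\end{thm}
\begin{proof}
The gauge transformations $e^{\hbar\pr{\zeta}{\rho}}\spc$ are single-valued on $\widetilde{\mc{K}}$. They do not depend on the alcove, and their composition along \eqref{chain} is the identity. Also
\[
\mf{s}_\theta(F)(\zeta+2\pi i\chi)=\mf{s}_\theta(F\otimes\mc{O}(\chi))(\zeta)\qquad\text{on }U_\theta.
\]
So the last claim follows from Theorem \ref{transport}.

The relations between the unnormalized functors are those of \cite{HLS}. We recall how they follow from Proposition \ref{faithful}. Let $\mf{a},\mf{b}$ be adjacent alcoves, and let $\delta$ be a generic point of their common wall. Let $\vartheta$ be a generic stability parameter which points from the side of $\mf{a}$ to the side of $\mf{b}$.

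Let $\chi_1$ and $\chi_2$ be weights allowed by $\mc{W}_{\mf{a}}$ and $\mc{W}_{\mf{b}}$ respectively. Both lie in $\delta+\Sigma$, so $\pr{\chi_2-\chi_1}{\omega}\leq\eta_\omega$. If equality holds for some $\omega\neq0$, then $\chi_1$ minimizes $\omega$ on $\delta+\Sigma$. This forces $\omega$ to be negative on $\mf{a}-\delta$, and hence $\pr{\vartheta}{\omega}>0$. So Proposition \ref{faithful} applies to $\mc{F}\in\mc{W}_{\mf{a}}$ and $\mc{F}'\in\mc{W}_{\mf{b}}$. Therefore the functor $\res_\vartheta^{-1}\res_\vartheta:\mc{W}_{\mf{b}}\to\mc{W}_{\mf{a}}$ sends $\mc{F}'$ to the object representing $\Hom(-,\mc{F}')$ on $\mc{W}_{\mf{a}}$. It is thus independent of such $\vartheta$.

By Salvetti's theorem \cite{Sa}, the fundamental groupoid of $\widetilde{\mc{K}}$ is generated by these wall crossings. The relations say that minimal galleries with the same ends agree. Along a minimal gallery, one $\vartheta$ serves for all the crossings, so the composite is $\res_\vartheta^{-1}\res_\vartheta$ and the relations hold. The construction is compatible with translations, since $\mc{W}_{\mf{a}+\chi}=\mc{W}_{\mf{a}}\otimes\chi$.

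Finally, let $\gamma$ be a trivial loop. By the above, $\Phi_\gamma\cong q^j\cdot\mathrm{id}$ for some $j$. The monodromy along $\gamma$ is trivial, so $\mf{s}_\theta(q^j\mc{O})=\mf{s}_\theta(\mc{O})$, and $j=0$.
\end{proof}

\subsection{The instanton moduli space}
For the Jordan quiver with $\mbf{v}=n$ and $\mbf{w}=r\geq1$, the moment map is flat by the proof of Lemma \ref{flat}. We have $\Lambda=\mbb{Z}$ and $\kappa=r$, and there are two chambers $\pm$. The alcoves are the intervals between consecutive fractions $a/b$ with $b\leq n$.

Let $\mf{a}$ and $\mf{b}$ be the two intervals adjacent to $a/b$. By Theorem \ref{main}, the monodromy of $M(n,r)$ around $z=(-1)^re^{2\pi ia/b}$ is induced by the autoequivalence
\[
\overline\Phi^{\mf{b}}_{+,-}\circ\overline\Phi^{\mf{a}}_{-,+}\qquad\text{of }D^b_T(M(n,r)).
\]
It is built from two quantizations whose parameters $\lambda/p$ lie on opposite sides of $a/b$. Up to the sign and scalar conventions for the connection, this is the monodromy which \cite{S21,Z24} express through the $R$-matrix of the slope $a/b$ subalgebra of the quantum toroidal algebra.

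\end{document}
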